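\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\TV{{\rm TV}}
\def\Tr{\operatorname{Tr}}
\def\erfc{\operatorname{erfc}}
\def\Im{\operatorname{Im}}
\def\sT{{\sf T}}
\def\normal{{\sf N}}
\def\sP{{\sf P}}
\def\cI{{\cal I}}
\def\cC{{\cal C}}
\def\de{{\rm d}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Eigenvalue tests in non-Gaussian noise:\\
From hidden submatrices to universality in total variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An $n\times n$ Wigner matrix may or may not have been perturbed by $\beta vv^\sT$, and only the eigenvalues are observed. Montanari, Reichman and Zeitouni proved that, for Gaussian noise and $\beta<1$, no test is reliable. We prove this for all noise with a smooth density and finite moments, and for every unit vector $v$. We also find the likelihood ratio of the eigenvalues, and with it the smallest possible error.

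This follows from a universality theorem for the entire spectrum. Up to a vanishing error in total variation, the joint law of all $n$ eigenvalues is the GOE law tilted by an explicit function of linear statistics.

For entries without a density we obtain the same conclusions after adding Gaussian noise of polynomially small variance. Under such noise, the adjacency eigenvalues of $G(n,1/2)$ cannot reliably detect a planted clique of size $(1-\eps)\sqrt n$.
\end{abstract}

\section{Introduction}

Suppose that a symmetric $n\times n$ matrix has independent entries of unit variance above the diagonal. Under the null hypothesis they are centered and identically distributed. Under the alternative, the entries of an unknown $L\times L$ principal submatrix have been increased by one. We must decide between the two from the eigenvalues alone. A test is called \emph{reliable} if both of its error probabilities tend to zero.

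The largest eigenvalue gives a reliable test when $L\ge(1+\eps)\sqrt n$. For Gaussian entries, Montanari, Reichman and Zeitouni \cite{MRZ} showed that no function of the eigenvalues does so when $L\le(1-\eps)\sqrt n$. Their proof applies a random rotation, which makes the planted direction uniform and preserves the noise, and then bounds the likelihood ratio of the rotated matrix. Both steps need Gaussian noise. Other Wigner matrices are not rotation invariant, and in non-Gaussian noise even a uniform direction can be detected below the spectral threshold if the entries are available \cite{PWBM}. The case of a clique planted in $G(n,1/2)$ was posed as an open problem in \cite{MRZ}. We obtain three results; earlier work is discussed in Section \ref{sec:related}.

\medskip\noindent{\bf Rank-one matrices in Wigner noise.}
After normalization, the problem above is that of detecting $\beta vv^\sT$ with $\|v\|=1$ and $\beta=L/\sqrt n$. We show that the threshold for eigenvalue tests is $\beta=1$ whenever the noise has a smooth density and finite moments. Below the threshold, the test of Chung and Lee \cite{CL}, previously known to be best among linear statistics, is best among all functions of the eigenvalues.

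\medskip\noindent{\bf Wigner spectra in total variation.}
We compute the density of the full eigenvalue law with respect to that of the Gaussian Orthogonal Ensemble (GOE). Without a spike it depends, asymptotically, only on the first, second and fourth power sums of the eigenvalues. Thus every property that holds for the GOE spectrum with probability tending to one, however fine, also holds for the spectrum of a smooth Wigner matrix.

\medskip\noindent{\bf The planted clique problem.}
For discrete entries, exact eigenvalues carry arithmetic information. We therefore add to each entry Gaussian noise of variance $n^{-c}$, for a small $c>0$. We prove that the spectral threshold for planted cliques is then exactly $\sqrt n$, and we compute the optimal error below it. We do not settle the question of \cite{MRZ} for the exact adjacency eigenvalues. Section \ref{sec:clique} explains why its answer is probably the opposite one.

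\section{Main results for spectral detection}

A \emph{Wigner matrix} is a symmetric matrix $W$ such that the variables $\sqrt nW_{ab}$, $a\le b$, are independent, centered and have all moments finite. They have a common law $\mu$ of variance one for $a<b$, and a common law $\mu_d$ for $a=b$. We write $w_2$ for the variance of $\mu_d$, and $w_3,w_4$ for the third and fourth moments of $\mu$. The GOE matrix $Z$ has $\mu=\normal(0,1)$ and $\mu_d=\normal(0,2)$.

For a symmetric matrix $A$, let $Q[A]$ be the law of its eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, and put
\[
A^{(u)}=\frac{A+\sqrt u\,Z}{\sqrt{1+u}},
\]
with a fresh independent $Z$. Then $Z^{(u)}$ is a GOE matrix, and $(A^{(s)})^{(u)}$ is distributed as $A^{(s+u+su)}$.

We call a law \emph{smooth} if it has a density $f$ such that $f''$ is locally absolutely continuous and
\[
\int\Big(\frac{|f''|^3}{f^2}+\frac{|f'''|^2}{f}\Big)<\infty .
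\]
Examples are finite Gaussian mixtures, the logistic and Gumbel laws, and densities proportional to $(1-x^2)_+^k$ with $k>5$. Throughout, $c>0$ is a small absolute constant, fixed in Section \ref{sec:prelim}.

\begin{definition}
Let $W$ be a Wigner matrix whose entry laws do not depend on $n$, with $w_2>0$ and $w_4>1$. The noise $H=W^{(u)}$ is \emph{admissible} if $u=u(n)\to0$ and one of the following holds:
\begin{itemize}
\item[(A)] $u=0$, and $\mu,\mu_d$ are smooth;
\item[(B)] $u\ge n^{-1+\eps}$ for some fixed $\eps>0$, and $\mu,\mu_d$ have infinite support;
\item[(C)] $u\ge n^{-c}$.
\end{itemize}
\end{definition}

The principal case is (A), where nothing is added and the eigenvalues are observed exactly. Define the Chebyshev polynomials by $T_j(2\cos\vartheta)=2\cos j\vartheta$. For $j\ge1$ set
\begin{gather*}
p_j=\sum_kT_j(\lambda_k)+n\delta_{j2},\qquad
\alpha_j={\bf 1}_{\{j\text{ even}\}}+(w_2-2)\delta_{j2}+(w_4-3)\delta_{j4},\\
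s_1^2=w_2,\qquad s_2^2=2(w_4-1),\qquad s_j^2=2j\quad(j\ge3).
\end{gather*}
Two sequences of laws are \emph{mutually contiguous} if the same sequences of events have vanishing probability under both. This excludes reliable tests. The \emph{error} of a test is the sum of its two error probabilities.

\begin{theorem}\label{thm:main}
Let $H$ be admissible, let $v=v(n)$ be any unit vectors, and let $\beta=\beta(n)\ge0$ satisfy $\limsup\beta<1$. Then $Q_0=Q[H]$ and $Q_1=Q[\beta vv^\sT+H]$ are mutually contiguous. Under $Q_0$,
\begin{equation}\label{eq:LR}
\log\frac{\de Q_1}{\de Q_0}=\sum_{1\le j\le\log n}\frac{\beta^j}{s_j^2}(p_j-\alpha_j)-\frac{\sigma^2}2+o_P(1),
\qquad \sigma^2=\sum_{j\ge1}\frac{\beta^{2j}}{s_j^2}.
\end{equation}
The smallest error of a test based on the eigenvalues is $\erfc(\sigma/\sqrt8)+o(1)$.
\end{theorem}

Gaussian noise satisfies (A), so this contains Theorem 1 of \cite{MRZ}. We deduce it from a comparison of both hypotheses with the GOE. Let $\varphi(\,\cdot\,;\alpha,s^2)$ denote the density of $\normal(\alpha,s^2)$.

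\begin{theorem}\label{thm:univ}
Under the assumptions of Theorem \ref{thm:main}, $Q[\beta vv^\sT+H]$ and $Q[Z]$ are mutually contiguous. Under $Q[Z]$,
\[
\frac{\de Q[\beta vv^\sT+H]}{\de Q[Z]}=\Lambda_n+o_P(1),\qquad
\Lambda_n=\prod_{1\le j\le\log n}\frac{\varphi(p_j;\alpha_j+\beta^j,s_j^2)}{\varphi(p_j;{\bf 1}_{\{j\text{ even}\}},2j)}.
\]
In particular, if $w_2=2$ and $w_4=3$, then $\|Q[H]-Q[Z]\|_\TV\to0$.
\end{theorem}

\begin{theorem}\label{thm:clique}
Let $A$ be the adjacency matrix of $G(n,1/2)$ under the null hypothesis, and of $G(n,1/2)$ with a planted clique of size $L$ under the alternative. Assume that $\beta=L/\sqrt n$ satisfies $\limsup\beta<1$ and that $u\ge n^{-c}$. Then the two laws of the eigenvalues of $A+\sqrt{un}\,Z$ are mutually contiguous. If also $u\to0$, the smallest error of a test based on these eigenvalues is $\erfc(\sigma/\sqrt8)+o(1)$, where
\[
\sigma^2=\frac{\beta^4}2+\sum_{j\ge3}\frac{\beta^{2j}}{2j}.
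\]
\end{theorem}

By passing to subsequences, we assume in all proofs that $\beta$ converges.

\subsection{Contiguity and tilting}

We will realize one eigenvalue law, approximately, by reweighting the probability space of the other. The weight need not be a function of the eigenvalues. The following lemma, in the spirit of Le Cam's lemmas, extracts the conclusions.

\begin{lemma}\label{lem:tilt}
Let $\lambda$ have law $Q=Q(n)$. On the same space let $h=h(n)\ge0$ have mean one and converge in law to a variable $\Lambda>0$ of mean one. Suppose that $Q'=Q'(n)$ satisfies
\begin{equation}\label{eq:tilt}
\sup_{|F|\le1}\Big|\int F\,\de Q'-\E[hF(\lambda)]\Big|\to0 .
\end{equation}
(a) Then $Q,Q'$ are mutually contiguous and $\|Q-Q'\|_\TV\le\frac12\E|\Lambda-1|+o(1)$.

\noindent(b) Suppose that $\Lambda_n\ge0$ is a function of $\lambda$, and that for all bounded continuous $\omega$ we have $\int\omega(\Lambda_n)\de Q\to\E\omega(\Lambda)$ and $\int\omega(\Lambda_n)\de Q'\to\E[\Lambda\omega(\Lambda)]$. Then $\de Q'/\de Q-\Lambda_n\to0$ in $Q$-probability.
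\end{lemma}

\begin{proof}
The variables $h$ are uniformly integrable and $1/h$ is tight. This gives (a).

For (b), let $(h_*,\Lambda_*)$ be a subsequential limit in law of $(h,\Lambda_n)$. Both coordinates are distributed as $\Lambda$. Taking $F=\omega(\Lambda_n)$ in \eqref{eq:tilt} gives $\E[h_*\mid\Lambda_*]=\Lambda_*$. Since $\E\sqrt{h_*}=\E\sqrt{\Lambda_*}$, strict concavity forces $h_*=\Lambda_*$. Hence $h-\Lambda_n\to0$ in probability. Truncating $\Lambda_n$ and using uniform integrability, we get the same for $\E[h\mid\lambda]-\Lambda_n$. Finally, \eqref{eq:tilt} implies $\de Q'/\de Q-\E[h\mid\lambda]\to0$ in $L^1(Q)$.
\end{proof}

\subsection{Method and structure of the paper}

Averaging a bounded spectral test over a small GOE perturbation gives a smooth, rotation-invariant function $\Phi$. We use this invariance, in place of invariance of the noise, in two ways.

First, the derivatives of $\Phi$ along cycles of off-diagonal entries are divided differences of its gradient. Bessel's inequality bounds all of them at once, and this forces the gradient to be almost a polynomial of moderate degree in the matrix. So $\Phi$ sees only the first few traces $p_j$. Second, $\Phi$ is unaffected by flipping the signs of eigenvectors. Averaging over these signs shows that a single entry has very little influence, which lets us reduce the added noise and, for smooth laws, remove it.

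Section \ref{sec:reduction} carries out both steps. Section \ref{sec:proof} couples the traces with Gaussian variables and proves Theorems \ref{thm:main} and \ref{thm:univ}. Section \ref{sec:clique} proves Theorem \ref{thm:clique}. The only input from random matrix theory is the local law, Lemma \ref{lem:local}.

\section{A smoothed model and a reduction}\label{sec:reduction}

\subsection{Preliminaries and notation}\label{sec:prelim}

We write $\|\cdot\|$ for Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, $e_a$ for the coordinate vectors, and $e=n^{-1/2}(1,\dots,1)^\sT$. Let $B_{ab}=e_ae_b^\sT+e_be_a^\sT$ for $a\ne b$ and $B_{aa}=e_ae_a^\sT$. The derivative in direction $B_{ab}$ is $\partial_{ab}$. An event holds \emph{w.h.p.} if its probability tends to one, and \emph{w.o.p.} if it fails with probability $O(n^{-K})$ for every $K$. From now on the entry laws of a Wigner matrix may depend on $n$, provided that $w_2$ and each standardized moment stay bounded. A zero diagonal is allowed.

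Let $\rho$ be the semicircle law on $[-2,2]$, let $\gamma_1>\dots>\gamma_n$ be its $n$-quantiles, and let $m(z)=\int\rho(\de x)/(x-z)$. Thus $m(\zeta+1/\zeta)=-\zeta$ for $|\zeta|<1$. The orthonormal polynomials $U_j$ of $\rho$, with $U_{-1}=0$, satisfy
\begin{gather}
xU_{j-1}=U_j+U_{j-2},\qquad T_j=U_j-U_{j-2},\qquad T_j'=jU_{j-1},\nonumber\\
\frac{\de}{\de s}U_j(A+sB)\Big|_{s=0}=\sum_{l+l'=j-1}U_l(A)BU_{l'}(A).\label{eq:cheb}
\end{gather}

Set
\[
t=n^{-c},\qquad \eta=t^4,\qquad D=\lceil\eta^{-2}\rceil,\qquad \cI=[-2-2D^{-2},2+2D^{-2}],
\]
and let $\Gamma$ be the ellipse $\{\zeta+1/\zeta:|\zeta|=1-1/D\}$. Its distance from $[-2,2]$ is at least $D^{-2}$. On $\cI\cup\Gamma$ and for $j\le D$ we have $|U_j|\le CD$ and $|T_j''|\le CD^4$.

A quantity is \emph{negligible} if it is $O(D^Cn^{-\kappa})$, where the exponents $C,\kappa>0$ are absolute and do not depend on $c$. Only finitely many pairs of exponents occur below. We choose $c$ so small that all the corresponding bounds tend to zero.

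\begin{lemma}[{\cite[Corollary 1.11 and Theorem 1.13]{AEK}}]\label{lem:local}
Let $W$ be a Wigner matrix, except that its entries need only have the prescribed variances and moment bounds, and not identical laws. Put $G(z)=(W-z)^{-1}$. For fixed $\eps>0$ and deterministic unit vectors $x,y$, w.o.p.\ the following hold for all $k$ and all $|z|\le10$ with $\Im z\ge n^{-1+\eps}$:
\[
|\lambda_k-\gamma_k|\le\frac{n^{\eps-2/3}}{\min(k,n+1-k)^{1/3}},\qquad
|\<x,G(z)y\>-m(z)\<x,y\>|\le\frac{n^\eps}{\sqrt{n\Im z}}.
\]
\end{lemma}

Here the row sums of the variances all equal $1+O(1/n)$, so the density in \cite{AEK} is $\rho$ up to a harmless dilation. Uniformity in $z$ follows by a net argument.

Let $d(z)=\min(1,{\rm dist}(z,[-2,2]))$. If $|\Im z|<n^{-1/3}$, move $z$ vertically to that height, using a Lipschitz constant $Cd(z)^{-2}$. This shows that w.o.p.
\begin{equation}\label{eq:iso}
|\<x,G(z)y\>-m(z)\<x,y\>|\le n^{-0.3}d(z)^{-2}\qquad(|z|\le9,\ d(z)\ge n^{-1/5}).
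\end{equation}
Cauchy's formula on $\Gamma$ and the bound on $|\lambda_k-\gamma_k|$ now give, w.o.p.\ for $0\le j,l\le D$,
\begin{equation}\label{eq:poly}
\<x,U_j(W)y\>=\delta_{j0}\<x,y\>+O(D^Cn^{-0.3}),\qquad \Tr U_j(W)U_l(W)=n\delta_{jl}+O(D^C).
\end{equation}

\subsection{Reduction to the Chebyshev traces}

Let $F$ be a measurable function of the spectrum with $|F|\le1$. For $u>0$, the function $\Phi(A)=\E F(A+\sqrt uZ)$ is smooth and invariant under orthogonal conjugation.

\begin{lemma}\label{lem:deriv}
(a) For every $A$ and $r\ge1$, $\|\nabla^r\Phi(A)\|_F^2\le r!\,(n/u)^r$.

\noindent(b) Let $A={\rm diag}(\lambda)$ have distinct diagonal entries. Put $M_k=\partial_{kk}\Phi(A)$ and, for $K\subseteq[n]$, define the divided difference $M[K]=\sum_{k\in K}M_k/\prod_{l\in K\setminus k}(\lambda_k-\lambda_l)$. Then
\[
\sum_kM_k^2\le n/u,\qquad \sum_{|K|=r}M[K]^2\le C_r(n/u)^r\quad(r\ge3).
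\]
(c) If $A$ has an orthonormal eigenbasis whose $a$th and $b$th coordinates are all at most $\sqrt\delta$ in absolute value, then $|\partial_{ab}^r\Phi(A)|\le C_r(n\delta/u)^{r/2}$.
\end{lemma}

\begin{proof}
(a) The matrix $\sqrt{n/2}\,Z$ is a standard Gaussian vector for the Frobenius inner product. By integration by parts, $(2u/n)^{r/2}\nabla^r\Phi$ is the expectation of $F$ times the $r$th Hermite tensor. Apply Bessel's inequality.

(b) The first bound is (a) with $r=1$. Let $K=\{k_1,\dots,k_r\}$, $k_{r+1}=k_1$, and $A(y)=A+\sum_iy_iB_{k_ik_{i+1}}$. Modulo the ideal generated by $y_1^2,\dots,y_r^2$,
\[
\det(z-A(y))=\prod_k(z-\lambda_k)-2y_1\cdots y_r\prod_{k\notin K}(z-\lambda_k).
\]
The eigenvalues are analytic near $y=0$. Modulo the same ideal, $\lambda_k$ moves by $2y_1\cdots y_r/\prod_{l\in K\setminus k}(\lambda_k-\lambda_l)$ if $k\in K$, and does not move otherwise. Hence
\[
\partial_{k_1k_2}\partial_{k_2k_3}\cdots\partial_{k_rk_1}\Phi(A)=2M[K].
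\]
Different sets $K$ give different entries of $\nabla^r\Phi$, so (a) applies.

(c) Let $x_k$ be the eigenbasis, $O=\sum_k\pm x_kx_k^\sT$ with independent uniform signs, and $B=B_{ab}$. Since $OAO=A$, we have $\partial_{ab}^r\Phi(A)=\<\nabla^r\Phi(A),\E(OBO)^{\otimes r}\>$. A product of two independent copies of $O$ is distributed as $O$, so
\[
\|\E(OBO)^{\otimes r}\|_F^2=\E\<B,OBO\>^r\le2^r\,\E\big(|O_{aa}O_{bb}|+O_{ab}^2\big)^r\le C_r\delta^r.
\]
The last step is Khintchine's inequality: each entry involved is a signed sum of variance at most $\delta$. Conclude by (a).
\end{proof}

An adjacency matrix has one very large eigenvalue, so we allow for an outlier. Fix $k_0\in\{1,2\}$; we take $k_0=1$ except in Section \ref{sec:clique}. An ordered vector $\lambda$ is \emph{regular} if
\[
\sum_{k\ge k_0}(\lambda_k-\gamma_k)^2\le n^{-1/20}.
\]
Let $p=(p_1,\dots,p_D)$, with the sums defining $p_j$ restricted to $k\ge k_0$. If $k_0=2$, we append a coordinate $p_0$, equal to $\sqrt n\lambda_1$ minus a deterministic constant.

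\begin{lemma}\label{lem:compare}
If $A,A'$ are deterministic and have regular spectra, then
\[
\|Q[A^{(t)}]-Q[A'^{(t)}]\|_\TV\le CD^6\big(\|p(A)-p(A')\|_\infty+n^{-1/20}\big).
\]
\end{lemma}

\begin{proof}
Take $u=t$ in the definition of $\Phi$. We first show that, at any regular $\lambda$ with distinct entries, there is a polynomial $P$ such that
\begin{equation}\label{eq:grad}
\deg P<D,\qquad \sup_\cI|P|\le D,\qquad |M_k-P(\lambda_k)|\le n^{-2}\quad(k\ge k_0).
\end{equation}
Regularity gives $|\lambda_k-\gamma_k|\le n^{-1/40}$ for $k\ge k_0$. So these $\lambda_k$ lie in $\cI$, and each subinterval of $[-2,2]$ of length $\eta$ contains at least $N=n\eta^{3/2}/C$ of them.

Fix a large integer $r$ and a point $x_0$ within $2\eta$ of $[-2,2]$. Choose $r-1$ such subintervals, at mutual distance at least $\eta$ and within $C_r\eta$ of $x_0$. Pick one eigenvalue uniformly from each, and let $K$ be the set of their indices. By Lemma \ref{lem:deriv}(b) and Markov's inequality, some outcome satisfies
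\[
\sum_{k\in K}M_k^2\le\frac{3n}{tN},\qquad
\sum_{k\notin K}M[K\cup\{k\}]^2\le\frac{C_r(n/t)^r}{N^{r-1}}.
\]
Let $P_{x_0}$ be the polynomial of degree at most $r-2$ interpolating the values $M_k$ at $\lambda_k$, $k\in K$. For $k\notin K$, Newton's formula reads
\[
M_k-P_{x_0}(\lambda_k)=M[K\cup\{k\}]\prod_{l\in K}(\lambda_k-\lambda_l).
\]
Therefore, whenever $|\lambda_k-x_0|\le\eta$,
\[
|M_k-P_{x_0}(\lambda_k)|^2\le C_r\,n\,\eta^{(r-1)/2}t^{-r}=C_r\,n\,t^{r-2}\le n^{-6},
\]
if $r$ is large in terms of $c$. By Lagrange's formula, the $j$th derivative of $P_{x_0}$ is at most $C_r\eta^{-j}(t\eta^{3/2})^{-1/2}\le C_r\eta^{-j-1}$ on $[x_0-\eta,x_0+\eta]$.

Glue these polynomials, for $x_0\in\eta{\mathbb Z}$, by a smooth partition of unity at scale $\eta$. The resulting function $\widetilde M$ on $\cI$ satisfies $|\widetilde M^{(j)}|\le C_{r,j}\eta^{-j-1}$ and $|M_k-\widetilde M(\lambda_k)|\le n^{-3}$. By Jackson's theorem, $\widetilde M$ is within $C_{r,j}\eta^{-1}(D\eta)^{-j}$ of a polynomial of degree less than $D$. Taking $j$ large proves \eqref{eq:grad}.

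By invariance and continuity we may assume that $A={\rm diag}(\lambda)$ and $A'={\rm diag}(\lambda+\Delta)$, both with distinct ordered entries. The segment $\lambda+s\Delta$, $0\le s\le1$, consists of regular vectors with distinct entries, and the derivative of $\Phi$ along it is $\sum_kM_k\Delta_k$. At each $s$, write $P=\sum_{j=1}^Db_jT_j'$. Orthonormality of the $U_j$ gives $|b_j|\le D$. By Taylor's formula,
\[
\sum_{k\ge k_0}T_j'(\lambda_k+s\Delta_k)\Delta_k=p_j(A')-p_j(A)+O(D^4n^{-1/20}).
\]
Replacing $M_k$ by the value of $P$ costs $O(1/n)$ in total. If $k_0=2$, the remaining term satisfies $|M_1\Delta_1|\le t^{-1/2}|p_0(A')-p_0(A)|$. Integrate over $s$ and take the supremum over $F$.
\end{proof}

Let $\pi$ be a Gaussian measure, possibly degenerate. We say that a random matrix $Y$ has \emph{profile} $\pi$ if it can be coupled with $g\sim\pi$ so that, w.h.p., its spectrum is regular and $\|p(Y)-g\|_\infty$ is negligible.

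\begin{lemma}\label{lem:transfer}
Suppose that $Y,Y'$ have profiles $\pi,\pi'$, that $\pi'\ll\pi$, and that the variables $h=\frac{\de\pi'}{\de\pi}(g)$, $g\sim\pi$, are uniformly integrable. Then \eqref{eq:tilt} holds with $\lambda$ the spectrum of $Y^{(t)}$ and $Q'=Q[Y'^{(t)}]$.
\end{lemma}

\begin{proof}
Reweight the joint law of $(Y,g)$ by $h$. Then $g$ has law $\pi'$, and by uniform integrability the events that held w.h.p.\ still do. Glue this coupling to that of $Y'$ along their Gaussian vectors. W.h.p.\ both spectra are regular and $\|p(Y)-p(Y')\|_\infty$ is negligible. Apply Lemma \ref{lem:compare} conditionally on $(Y,Y')$.
\end{proof}

\subsection{Reduction to noise of variance $n^{-c}$}

\begin{lemma}\label{lem:match}
Let $n^{-1+\eps}\le u\to0$ and $\limsup\beta<1$. If the entry laws of two Wigner matrices $W,W'$ have the same first $r>8/\eps$ moments, then
\[
\|Q[\beta vv^\sT+W^{(u)}]-Q[\beta vv^\sT+W'^{(u)}]\|_\TV\to0.
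\]
\end{lemma}

\begin{proof}
Put $\beta'=\beta\sqrt{1+u}$. We compare $\E\Phi(\beta'vv^\sT+W)$ with $\E\Phi(\beta'vv^\sT+W')$ by replacing one entry at a time. At the step for $(a,b)$, let $A(x)$ be the current matrix with its noise entry $(a,b)$ set to $x$.

Apply Lemma \ref{lem:local} to the current noise matrix at $\Im z=n^{-1+\eps/2}$. W.o.p., its resolvent compressed to the span of $v,e_a,e_b$ is $m(z)+o(1)$ times the identity. Since $|1+\beta'm|\ge1-\beta'$, the Sherman--Morrison formula shows that the compression stays bounded when $\beta'vv^\sT$ is added. By a Neumann series, it also stays bounded when the entry $(a,b)$ is changed by at most $2n^{-0.4}$.

A unit eigenvector $y$ with eigenvalue $E$ satisfies $y_a^2\le\Im z\cdot\Im G_{aa}(z)$ for ${\rm Re}\,z=E$. Hence, w.o.p.\ over the other entries, Lemma \ref{lem:deriv}(c) applies to all $A(x)$, $|x|\le n^{-0.4}$, with $\delta=Cn^{-1+\eps/2}$.

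Expand $\Phi(A(x))$ to order $r$ at $x=0$. The Taylor polynomial has the same expectation under both entry laws. The expected remainder is
\[
O\big((\delta/u)^{(r+1)/2}\big)=O\big(n^{-\eps(r+1)/4}\big)=o(n^{-2}),
\]
where the exceptional events, including $|x|>n^{-0.4}$, are handled by Lemma \ref{lem:deriv}(a). Sum over the entries. All bounds are uniform in $F$.
\end{proof}

The next lemma is a version of the reverse heat flow of \cite{EPRSY}.

\begin{lemma}\label{lem:heat}
Let $\mu$ be centered and smooth, with all moments finite. For small $s>0$ there is a centered law $\nu_s$ of variance ${\rm Var}(\mu)-s$ whose moments tend to those of $\mu$ as $s\to0$, and such that the squared Hellinger distance between $\mu$ and $\nu_s*\normal(0,s)$ is $O(s^3)$.
\end{lemma}

\begin{proof}
Let $\sP_s$ be convolution with $\normal(0,s)$, and write $\overline\phi=s^{-1}\int_0^s\sP_u\phi\,\de u$. Put $q=f-sf''/2$. Differentiating $\sP_u(f-uf''/2)$ in $u$ gives, with $\xi\sim\normal(0,1)$,
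\[
(\sP_sq-f)(x)=-\frac14\int_0^s\sqrt u\;\E[\xi f'''(x+\sqrt u\xi)]\,\de u .
\]
By Cauchy--Schwarz, $\int(\sP_sq-f)^2/\bar f\le s^3\int|f'''|^2/f$.

Also $|\bar f-f|\le\frac s2\overline{|f''|}$. On the set $B=\{\bar f>2f\}$ we thus have $\bar f\le s\overline{|f''|}$, and H\"older's inequality gives $\int_B\bar f\le s^3\int|f''|^3/f^2$. Consequently
\[
\int_{B^c}\frac{(\sP_sq-f)^2}f+\int_B|\sP_sq-f|=O(s^3),
\]
and this bounds $\int(\sqrt{(\sP_sq)_+}-\sqrt f)^2$.

The negative part of $q$ satisfies $q_-\le\min(s^3|f''|^3/f^2,\ s^2|f''|^2/f)$. So the probability density $q_+/\int q_+$ is within $O(s^3)$ of $q$ in $L^1$. By H\"older's inequality, each of its moments is within $O(s^2)$ of the corresponding moment of $q$. The moments of $q$ tend to those of $f$, and $q$ has mean zero and variance ${\rm Var}(\mu)-s$.

Define $\nu_s$ by correcting the mean and variance of $q_+/\int q_+$ with an affine map. This moves a sample by $O(s^2)$ in $L^2$. After convolution with $\normal(0,s)$, it costs $O(s^4/s)$ in relative entropy, and hence in squared Hellinger distance.
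\end{proof}

\begin{lemma}\label{lem:reduce}
Under the assumptions of Theorem \ref{thm:main}, there are Wigner matrices $W'$, with parameters $w_2'\to w_2$ and $w_4'\to w_4$, such that $\|Q[\beta vv^\sT+H]-Q[\beta vv^\sT+W'^{(t)}]\|_\TV\to0$.
\end{lemma}

\begin{proof}
If $u\ge t$, take $W'=W^{(s)}$ with $s+t+st=u$. This covers case (C).

In case (B) we may then assume $u<t$. Define $s\to0$ by $s+u+su=t$, and fix $r>8/\eps$. Requiring that the entries of $W'^{(s)}$ and $W$ have the same first $2r$ moments prescribes $2r$ moments for each entry law of $W'$. These converge to the moments of $\mu$ or $\mu_d$, whose Hankel matrices are positive definite because the supports are infinite. For large $n$, Gauss quadrature therefore gives laws with $r$ uniformly bounded atoms that have the first $2r-1$ prescribed moments. Apply Lemma \ref{lem:match} to $W$ and $W'^{(s)}$. This argument also works if the entry laws of $W$ depend on $n$, provided their moments converge to those of laws with infinite support.

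In case (A), use Lemma \ref{lem:heat} with $s=n^{-3/4}$ off the diagonal and with $2s$ on it. Squared Hellinger distance is subadditive over independent entries, and $n^2s^3\to0$. So $H$ is within $o(1)$ in total variation of $W_1^{(u)}$, where $u=s/(1-s)$ and the entry moments of the Wigner matrix $W_1$ converge to those of $W$. The previous paragraph applies.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:univ}}\label{sec:proof}

We need the central limit theorem for linear statistics \cite{BY,LP} in dimension $D$, with a polynomial rate. We prove it by the cumulant expansion of \cite{LP} and Stein's method.

\begin{lemma}\label{lem:clt}
Every Wigner matrix $W$ has profile $\bigotimes_{j=1}^D\normal(\alpha_j,s_j^2)$. If $w_3=0$, the coupling may include $q=n^{-1/2}\sum_{a\ne b}W_{ab}$, approximated by a further independent $\normal(0,2)$ coordinate.
\end{lemma}

\begin{proof}
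Regularity follows from Lemma \ref{lem:local}. Let $\Psi$ and all its partial derivatives of order at most four be bounded by one. We claim that, for $j\le D$,
\begin{equation}\label{eq:stein}
\E[(p_j-\alpha_j)\Psi(p)]=s_j^2\,\E[\partial_j\Psi(p)]+O(D^Cn^{-1/10}).
\end{equation}
Multiply the polynomials $T_k,U_k$ by a smooth cutoff at scale $D^{-2}$ that is supported in $\cI$ and equals one on $[-2-D^{-2},2+D^{-2}]$. W.o.p.\ this changes nothing in a neighborhood of $W$. Write $U_k$ for $U_k(W)$ and put $\phi_{ab}=\Psi(p)(U_{j-1})_{ab}$. Representing the cut-off functions as Fourier integrals shows that $|\partial_{ab}^r\phi_{ab}|\le D^C$ for $r\le4$ and all $W$.

For a centered variable $x$ with cumulants $\kappa_r$, we have \cite{LP}
\[
\E[x\phi(x)]=\sum_{r=1}^R\frac{\kappa_{r+1}}{r!}\E\phi^{(r)}(x)+O\big(\E|x|^{R+2}\sup|\phi^{(R+1)}|\big).
\]
Use this with $R=3$ off the diagonal and $R=1$ on it. We get
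\[
\E[\Psi\Tr WU_{j-1}]=\E[\Sigma_2+\Sigma_3+\Sigma_4]+O(D^Cn^{-1/2}),
\]
where
\[
\Sigma_2=\frac1n\sum_{a\ne b}\partial_{ab}\phi_{ab}+\frac{w_2}n\sum_a\partial_{aa}\phi_{aa},\quad
\Sigma_3=\frac{w_3}{2n^{3/2}}\sum_{a\ne b}\partial_{ab}^2\phi_{ab},\quad
\Sigma_4=\frac{w_4-3}{6n^2}\sum_{a\ne b}\partial_{ab}^3\phi_{ab}.
\]
We evaluate these sums on the event \eqref{eq:poly}, writing $\approx$ for equality up to $O(D^Cn^{-1/10})$. We have $\partial_{ab}p_k=2k(U_{k-1})_{ab}$ for $a\ne b$, and $\partial_{aa}p_k=k(U_{k-1})_{aa}$. By \eqref{eq:cheb},
\begin{align*}
\Sigma_2&=\frac\Psi n\sum_{l+l'=j-2}\big(\Tr U_l\Tr U_{l'}+\Tr U_lU_{l'}\big)
+\frac2n\sum_kk\,\partial_k\Psi\Tr U_{k-1}U_{j-1}+\frac{w_2-2}n\sum_a\partial_{aa}\phi_{aa}\\
&\approx\Psi\big(2\Tr U_{j-2}-n\delta_{j2}+{\bf 1}_{\{j\text{ even}\}}+(w_2-2)\delta_{j2}\big)+\big(2j+(w_2-2)\delta_{j1}\big)\partial_j\Psi .
\end{align*}

Next, $\partial_{ab}^r\phi_{ab}$ is a sum of at most $D^C$ terms. Each is a derivative of $\Psi$ times a product of entries of the $U_l$ in which the indices $a$ and $b$ occur $r+1$ times each.

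For $r=2$ such a product has one or three off-diagonal factors. By \eqref{eq:poly}, we may drop the terms with three, and replace diagonal entries of $U_l$ by $\delta_{l0}$ in the others. This changes $\Sigma_3$ by $O(D^Cn^{1/2-0.6})$. What remains is a combination of the sums
\[
n^{-3/2}\sum_{a\ne b}(U_l)_{ab}=n^{-3/2}\big(n\<e,U_le\>-\Tr U_l\big)=O(Dn^{-1/2}).
\]
Thus $\Sigma_3\approx0$.

For $r=3$ we may replace every $U_l$ by $\delta_{l0}$ times the identity. Under this replacement, $\partial_{ab}^r(U_k)_{ab}$ becomes $r!\,\delta_{kr}$ for odd $r$ and zero for even $r$. In particular $\partial_{ab}^2p_k$ becomes $4\delta_{k2}$. Hence
\[
\Sigma_4\approx(w_4-3)\big(\delta_{j4}\Psi+2\delta_{j2}\partial_2\Psi\big).
\]
Since $\Tr WU_{j-1}-2\Tr U_{j-2}+n\delta_{j2}=p_j$, this proves \eqref{eq:stein}.

Now suppose $w_3=0$ and let $\Psi$ also depend on $q$. Then $\Sigma_3=0$. As $\partial_{ab}q=2n^{-1/2}$, the new terms in $\Sigma_2$ and $\Sigma_4$ are $O(D^Cn^{-1/2})$. The expansion with $R=2$ also gives
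\[
\E[q\Psi]=n^{-3/2}\sum_{a\ne b}\E\,\partial_{ab}\Psi+O(D^Cn^{-1/2})\approx2\,\E\,\partial_q\Psi .
\]
So \eqref{eq:stein} extends to this coordinate.

Finally, let $g$ be an independent Gaussian vector with the claimed law. Differentiate $\E\psi(\sqrt s\,(p-\alpha)+\sqrt{1-s}\,(g-\alpha))$ in $s$, and use \eqref{eq:stein} and Gaussian integration by parts. This gives $|\E\psi(p)-\E\psi(g)|=O(D^Cn^{-1/10})$ whenever the partial derivatives of $\psi$ of orders one to five are bounded by one. Mollifying a $1$-Lipschitz function at scale $\delta$ then bounds the Wasserstein distance by $O(D^C(\delta+\delta^{-4}n^{-1/10}))$. Take $\delta=n^{-1/50}$. Kantorovich duality and Markov's inequality give the coupling.
\end{proof}

\begin{lemma}\label{lem:spike}
Let $\beta\ge0$ and $\limsup\beta<1$. Let $A$ be symmetric with resolvent $G$, and suppose that
\[
\|A\|\le2+Cn^{-1/4},\qquad \sum_k(\lambda_k(A)-\gamma_k)^2\le Cn^{-1/13},\qquad |\<v,G(z)v\>-m(z)|\le Cn^{-1/4}d(z)^{-2}
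\]
for $z$ as in \eqref{eq:iso}. Then $Y=A+\beta vv^\sT$ satisfies $\sum_k(\lambda_k(Y)-\gamma_k)^2=O(n^{-1/13})$, and $p_j(Y)-p_j(A)-\beta^j$ is negligible for $j\le D$.
\end{lemma}

\begin{proof}
We have $\det(Y-z)/\det(A-z)=1+\beta\<v,G(z)v\>$. Since $|m|\le1$, this does not vanish on $[2+n^{-1/10},4]$. So $\lambda_1(Y)\le2+n^{-1/10}$, and interlacing gives the first claim.

On $\Gamma$, the ratio of determinants is $(1+\beta m(z))(1+\eps(z))$ with $\eps$ negligible. The argument principle gives
\begin{equation}\label{eq:contour}
p_j(Y)-p_j(A)=\frac1{2\pi i}\oint_\Gamma T_j\,\de\log(1+\beta m)-\frac1{2\pi i}\oint_\Gamma T_j'\log(1+\eps)\,\de z .
\end{equation}
The second term is negligible. The substitution $z=\zeta+1/\zeta$ reverses orientation and turns the first into $\frac1{2\pi i}\oint(\zeta^j+\zeta^{-j})\frac{\beta\,\de\zeta}{1-\beta\zeta}=\beta^j$.
\end{proof}

A Wigner matrix satisfies the hypotheses of this lemma w.o.p. Therefore
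\begin{equation}\label{eq:profile}
\beta vv^\sT+W\quad\text{has profile}\quad\textstyle\bigotimes_{j=1}^D\normal(\alpha_j+\beta^j,s_j^2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
By Lemma \ref{lem:reduce} we may replace $H$ by $W'^{(t)}$. The observed matrix is then $Y'^{(t)}$, where $Y'=\beta\sqrt{1+t}\,vv^\sT+W'$. Let $Y$ be a GOE matrix, so that $Q[Y^{(t)}]=Q[Z]$. Both $Y$ and $Y'$ have profiles $\pi,\pi'$ given by \eqref{eq:profile}.

Their parameters converge to those of two Gaussian product measures $\pi_\infty,\pi_\infty'$ on $\R^{\mathbb N}$. These are equivalent: all variances are positive, they agree for $j\ge3$, and the differences of the means decay geometrically. For the same reasons, $h=\frac{\de\pi'}{\de\pi}(g)$ converges in law to $\Lambda=\de\pi_\infty'/\de\pi_\infty$ under $\pi_\infty$. The limit is positive and has mean one, so $h$ is uniformly integrable. Lemma \ref{lem:transfer} gives \eqref{eq:tilt}, and Lemma \ref{lem:tilt}(a) gives mutual contiguity.

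Now apply \eqref{eq:profile} to the observed matrices $Y^{(t)}$ and $Y'^{(t)}=\beta vv^\sT+W'^{(t)}$ themselves. The function $\log\Lambda_n$ is quadratic in $p_1,p_2$ and linear, with summable coefficients, in the other $p_j$. So under the two eigenvalue laws, $\Lambda_n$ converges in law to $\Lambda$ under $\pi_\infty$ and under $\pi_\infty'$ respectively. Lemma \ref{lem:tilt}(b) identifies the density.

If $\beta=0$, $w_2=2$ and $w_4=3$, then $\Lambda=1$, and the last assertion follows from Lemma \ref{lem:tilt}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:univ} with $\beta$ and with $0$, and divide the two densities. This gives mutual contiguity and \eqref{eq:LR}. By Lemma \ref{lem:clt}, the right side of \eqref{eq:LR} is asymptotically $\normal(-\sigma^2/2,\sigma^2)$ under $Q_0$. By the Neyman--Pearson lemma, the smallest error is $\int\min(1,\de Q_1/\de Q_0)\,\de Q_0=\erfc(\sigma/\sqrt8)+o(1)$.
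\end{proof}

\subsection{Some remarks and consequences}

\noindent{\bf Tightness of the threshold.} For $\beta\ge1+\eps$ the top eigenvalue gives a reliable test; see for instance \cite{KY}. If $\beta\to1$, formula \eqref{eq:contour} on a fixed contour shows that each fixed $p_j$ is shifted by $1+o(1)$. Since $\sum_js_j^{-2}=\infty$, finitely many traces achieve arbitrarily small error. So the condition $\limsup\beta<1$ cannot be weakened.

\medskip\noindent{\bf The optimal test.} We have $\sum_j\beta^jT_j(x)/j=-\log(1-\beta x+\beta^2)$. Up to scale and centering, the sum in \eqref{eq:LR} is therefore the corrected log-determinant statistic of \cite{CL}, and our optimal error is the error computed there for that test.

\medskip\noindent{\bf Some regularity is necessary.} Suppose that $u=0$ and $\mu_d$ is purely atomic. The trace then lies in a countable set under the null hypothesis, and in its translate by $\beta$ under the alternative. For all $\beta$ outside a countable set, the two eigenvalue laws are mutually singular.

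\section{The planted clique model}\label{sec:clique}

Let $\cC$ be the clique, with $\cC=\emptyset$ and $\beta=0$ under the null hypothesis. We work with $X=(2A+I)/\sqrt n$ and with $k_0=2$. Let $S$ be a symmetric matrix of independent uniform signs with zero diagonal. For $0\le u\le1$ put $\theta=(1+u)^{-1/2}$. We can write
\[
X^{(u)}=W-R+\theta\beta\,vv^\sT+\theta\sqrt n\,ee^\sT .
\]
Here $W=(S/\sqrt n)^{(u)}$ is a Wigner matrix with $w_3=0$, and $v$ is the normalized indicator of $\cC$. The matrix $R$ equals $\theta(S+I)/\sqrt n$ on $\cC\times\cC$ and vanishes elsewhere. Note that $R$ is independent of $W_0=W-R$, that $\Tr R=\theta\beta$, and that $\|R\|_F=\theta\beta$. Set $p_0=\sqrt n(\lambda_1-\theta\sqrt n)-1/\theta$.

\begin{lemma}\label{lem:clique}
With $\alpha_j,s_j$ the parameters of $W$, the matrix $X^{(u)}$ has profile
\[
\normal(\theta\beta^2,2)\otimes\bigotimes_{j=1}^D\normal\big(\alpha_j+(\theta\beta)^j{\bf 1}_{\{j\ge3\}},\,s_j^2\big).
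\]
\end{lemma}

\begin{proof}
All statements in this proof hold w.h.p. For $W$, $W_0$ and $Y=W_0+\theta\beta vv^\sT$, the traces $p_j$ are taken over all eigenvalues.

\emph{Step 1: $W_0$ satisfies the hypotheses of Lemma \ref{lem:spike}.}
Apply Lemma \ref{lem:local} to a principal submatrix of $S$ of order $\lceil\sqrt n\rceil$ containing $\cC$. This gives $\|R\|\le Cn^{-1/4}$, and hence the norm bound on $W_0$. By the resolvent identity, \eqref{eq:iso} holds for $W_0$ with $Cn^{-1/4}$ in place of $n^{-0.3}$.

Let $y$ be a unit eigenvector of $W-sR$, $0\le s\le1$, with eigenvalue $E$, and put $z=E+in^{-1/6}$. By the resolvent identity and Lemma \ref{lem:local}, the $\cC\times\cC$ block of $(W-sR-z)^{-1}$ has norm at most
\[
\|R\|n^{1/3}+1+Ln^{\eps-5/12}=O(n^{1/12+\eps}).
\]
Since $yy^\sT\preceq n^{-1/6}\Im(W-sR-z)^{-1}$, we get $\sum_{a\in\cC}y_a^2\le n^{-1/13}$. So as $s$ goes from $0$ to $1$, each eigenvalue moves by at most $\|R\|n^{-1/13}$. The sum of the displacements is at most the nuclear norm of $R$, which is at most $L\|R\|$. The sum of their squares is thus $O(n^{-1/13})$.

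\emph{Step 2: the traces of $W_0$.}
Write $U_l$ for $U_l(W_0)$. By \eqref{eq:cheb} and Taylor's formula,
\[
p_j(W)-p_j(W_0)=j\Tr U_{j-1}R+\frac j2\sum_{l+l'=j-2}\Tr U_lRU_{l'}R+O(D^C\|R\|\,\|R\|_F^2).
\]
Also $\|U_l-U_l(W)\|\le D^C\|R\|$, and the same holds in Frobenius norm.

In the first term, by \eqref{eq:poly}, the diagonal of $R$ contributes $\theta\beta\delta_{j1}$ up to a negligible error. Given $W_0$, the off-diagonal contribution is centered with variance at most $D^CL/n$, so it is negligible for all $j\le D$.

In the second term, $l=l'=0$ contributes $(\theta\beta)^2\delta_{j2}$. For $l\ge1$, the $\cC\times\cC$ block of $U_l$ has Frobenius norm at most $D^C(Ln^{-0.3}+1)$. Every other summand is therefore $O(D^Cn^{0.2}\|R\|\,\|R\|_F)=O(D^Cn^{-1/20})$. Hence $p_j(W_0)=p_j(W)-(\theta\beta)^j{\bf 1}_{\{j\le2\}}$ up to a negligible error.

\emph{Step 3: the two spikes.}
Lemma \ref{lem:spike} applies to $Y$, and interlacing shows that the spectrum of $X^{(u)}=Y+\theta\sqrt n\,ee^\sT$ is regular. Since $\<e,v\>^2\le n^{-1/2}$, expanding a $2\times2$ determinant gives, on $\Gamma$,
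\[
\frac{\det(X^{(u)}-z)}{\det(W_0-z)}=\theta\sqrt n\;m(z)\,(1+\theta\beta m(z))\,(1+\eps(z)),
\]
with $\eps$ negligible. We argue as in \eqref{eq:contour}. The extra factor $m$ contributes nothing, because $\oint(\zeta^j+\zeta^{-j})\,\de\zeta/\zeta=0$ for $j\ge1$. So $p_j(X^{(u)})-p_j(W_0)-(\theta\beta)^j$ is negligible.

The top eigenvalue satisfies $\lambda_1=\theta\sqrt n+O(1)$ and $\theta\sqrt n\,\<e,(\lambda_1-Y)^{-1}e\>=1$. Expanding in $1/\lambda_1$,
\[
\sqrt n(\lambda_1-\theta\sqrt n)=\sqrt n\<e,Ye\>+\|Ye\|^2/\theta+O\big(|\<e,Ye\>|+n^{-1/2}\big).
\]
We have $\|(Y-W)e\|=O(n^{-1/4})$. By \eqref{eq:poly}, both $\<e,Ye\>$ and $\|Ye\|^2-1$ are negligible. Moreover $\sqrt n\<e,Ye\>=q(W)+\theta\beta^2+O(n^{-1/4})$, by Chebyshev's inequality applied to $\<e,Re\>$ and $\Tr W$. So $p_0-q(W)-\theta\beta^2$ is negligible. Lemma \ref{lem:clt} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clique}]
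Apply Lemma \ref{lem:clique} with no added noise. The coordinates $j=1,2$ are then the same point masses under both hypotheses. The other coordinates differ by a Gaussian shift, and its likelihood ratio $h$ converges in law to $\exp(\sigma\xi-\sigma^2/2)$ with $\xi\sim\normal(0,1)$. By Lemmas \ref{lem:transfer} and \ref{lem:tilt}(a), the two laws of the spectrum of $X^{(t)}$ are mutually contiguous, and every test has error at least $\erfc(\sigma/\sqrt8)-o(1)$.

The observed spectrum is an affine image of that of $X^{(4u)}$. Since $4u\ge t$, it is obtained from the spectrum of $X^{(t)}$ by a Markov kernel that does not depend on the hypothesis. Both conclusions are preserved by such a kernel.

If $u\to0$, apply Lemma \ref{lem:clique} to $X^{(4u)}$. The statistic
\[
\frac{\beta^2}2p_0+\sum_{3\le j\le\log n}\frac{\beta^j}{2j}(p_j-\alpha_j)
\]
is asymptotically $\normal(0,\sigma^2)$ under the null and $\normal(\sigma^2,\sigma^2)$ under the alternative. Thresholding it at $\sigma^2/2$ attains the stated error.
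\end{proof}

\noindent{\bf Exact eigenvalues.} Let $J$ be the all-ones matrix and let $0<\tau\le n^{-2}$ be irrational. Theorem \ref{thm:clique} remains true for $A+\tau J$ in place of $A$, since the shift changes the law of the noisy matrix by $o(1)$ in total variation. Without the noise, it fails completely.

Indeed, $\det(z-A-\tau J)$ is affine in $\tau$ with coefficients in ${\mathbb Z}[z]$. So the spectrum of $A+\tau J$ determines the spectra of the graph and of its complement. By a theorem of Xiang \cite{Xiang}, these two spectra w.h.p.\ determine $G(n,1/2)$ up to isomorphism. Reject the null hypothesis when some graph with the observed spectrum contains a clique of size $L$. This test is reliable for every $L\ge2\log_2n$.

Haemers' conjecture \cite{Haemers}, which is open, asserts that the spectrum of $A$ alone w.h.p.\ determines the graph. It would make the same test reliable for $\tau=0$.

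\section{Related work}\label{sec:related}

For Gaussian noise, the likelihood ratio of the eigenvalues is a spherical integral. Its limit law was found by Onatski, Moreira and Hallin \cite{OMH} for covariance matrices, and follows from the work of Baik and Lee \cite{BL} for the GOE. The Gaussian case of \eqref{eq:LR} is thus known.

For other noise, Perry, Wein, Bandeira and Moitra \cite{PWBM} studied the law of the full matrix with a random spike. They proved contiguity in a range governed by the prior and by the Fisher information of the noise. That range stops strictly short of $\beta=1$ for non-Gaussian noise, and such results cannot cover a hidden submatrix of size of order $\sqrt n$, which exhaustive search always finds. Chung and Lee \cite{CL} proved the central limit theorem for linear statistics with an arbitrary spike, and optimized over these statistics. Banerjee and Ma \cite{BM} analyzed such tests for block models. Moitra and Wein \cite{MW} and Nagda and Wein \cite{NW} showed, under complexity conjectures, that the optimal linear statistic is best among efficient tests in the Gaussian model.

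Closest to Lemma \ref{lem:compare} is the recent work of Chen and Li \cite{ChenLi}. Using the dynamics of the eigenvalues, they show that, after a fixed amount of Gaussian noise, vanishing low-degree advantage forces the spectral laws to be close in total variation. They also show that the noise is essential in that generality. In our problems the low-degree advantage does not vanish. The added noise is polynomially small, and for smooth Wigner matrices it is absent.

Our overall plan is the familiar one from proofs of universality: treat matrices with a Gaussian component \cite{Johansson,ESY}, then remove the component. The removal by reverse heat flow comes from \cite{EPRSY}, and the removal by moment matching from \cite{Chatterjee,TV}. Zhang \cite{Zhang} matched arbitrarily many moments to study small gaps. The principle that Dyson Brownian motion remembers only linear statistics underlies the homogenization results of \cite{BEYY,Bourgade}. These works treat local statistics or extreme gaps. We know of no earlier determination, in total variation, of the joint law of all eigenvalues of a general smooth Wigner matrix. Lemma \ref{lem:deriv}(b),(c) is what allows us to treat arbitrary bounded tests.

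\section{Conclusion}

For smooth Wigner noise and $\beta<1$, the eigenvalues carry no information about a spike beyond what is in the Chebyshev traces. The same is true for discrete noise and for planted cliques after a polynomially small Gaussian perturbation.

Three questions remain. We expect Theorems \ref{thm:main} and \ref{thm:univ} to hold with $u=0$ for every density with finite moments. For the uniform or Laplace density our proof still needs $u\ge n^{-1+\eps}$.

For planted cliques we have not optimized $c$. The natural goal is noise of variance $n^{-1+\eps}$, as in case (B). The obstacle is that a law with a Gaussian component cannot match four moments of a random sign.

Finally, it remains to decide unconditionally whether the exact adjacency eigenvalues detect a clique of size $(1-\eps)\sqrt n$. In view of Section \ref{sec:clique}, we expect that they do, for arithmetic reasons.

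\begin{thebibliography}{99}\small
\bibitem{AEK} O.~Ajanki, L.~Erd\H os and T.~Kr\"uger, Universality for general Wigner-type matrices, \emph{Probab. Theory Related Fields} 169 (2017); arXiv:1506.05098.
\bibitem{BY} Z.~Bai and J.~Yao, On the convergence of the spectral empirical process of Wigner matrices, \emph{Bernoulli} 11 (2005).
\bibitem{BL} J.~Baik and J.~O.~Lee, Fluctuations of the free energy of the spherical Sherrington--Kirkpatrick model, \emph{J. Stat. Phys.} 165 (2016).
\bibitem{BM} D.~Banerjee and Z.~Ma, Optimal hypothesis testing for stochastic block models with growing degrees, preprint (2017).
\bibitem{Bourgade} P.~Bourgade, Extreme gaps between eigenvalues of Wigner matrices, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{BEYY} P.~Bourgade, L.~Erd\H os, H.-T.~Yau and J.~Yin, Fixed energy universality for generalized Wigner matrices, \emph{Comm. Pure Appl. Math.} 69 (2016).
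\bibitem{Chatterjee} S.~Chatterjee, A generalization of the Lindeberg principle, \emph{Ann. Probab.} 34 (2006).
\bibitem{ChenLi} X.~Chen and S.~Li, Low-degree hardness rules out eigenvalue tests but not eigenvector tests, arXiv:2611.34728.
\bibitem{CL} H.~W.~Chung and J.~O.~Lee, Weak detection in the spiked Wigner model, arXiv:1809.10827.
\bibitem{EPRSY} L.~Erd\H os, S.~P\'ech\'e, J.~Ram\'irez, B.~Schlein and H.-T.~Yau, Bulk universality for Wigner matrices, \emph{Comm. Pure Appl. Math.} 63 (2010).
\bibitem{ESY} L.~Erd\H os, B.~Schlein and H.-T.~Yau, Universality of random matrices and local relaxation flow, \emph{Invent. Math.} 185 (2011).
\bibitem{Haemers} W.~Haemers, Are almost all graphs determined by their spectrum?, \emph{Not. S. Afr. Math. Soc.} 47 (2016).
\bibitem{Johansson} K.~Johansson, Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices, \emph{Comm. Math. Phys.} 215 (2001).
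\bibitem{KY} A.~Knowles and J.~Yin, The isotropic semicircle law and deformation of Wigner matrices, \emph{Comm. Pure Appl. Math.} 66 (2013).
\bibitem{LP} A.~Lytova and L.~Pastur, Central limit theorem for linear eigenvalue statistics of random matrices with independent entries, \emph{Ann. Probab.} 37 (2009).
\bibitem{MW} A.~Moitra and A.~S.~Wein, Precise error rates for computationally efficient testing, arXiv:2311.00289.
\bibitem{MRZ} A.~Montanari, D.~Reichman and O.~Zeitouni, On the limitation of spectral methods: From the Gaussian hidden clique problem to rank one perturbations of Gaussian tensors, arXiv:1411.6149.
\bibitem{NW} A.~Nagda and A.~S.~Wein, From weak to strong testing in Gaussian models, arXiv:2609.36050.
\bibitem{OMH} A.~Onatski, M.~Moreira and M.~Hallin, Asymptotic power of sphericity tests for high-dimensional data, \emph{Ann. Statist.} 41 (2013).
\bibitem{PWBM} A.~Perry, A.~S.~Wein, A.~Bandeira and A.~Moitra, Optimality and sub-optimality of PCA I: Spiked random matrix models, \emph{Ann. Statist.} 46 (2018).
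\bibitem{TV} T.~Tao and V.~Vu, Random matrices: universality of local eigenvalue statistics, \emph{Acta Math.} 206 (2011).
\bibitem{Xiang} Z.~Xiang, Almost all graphs are determined by their generalized spectrum, arXiv:2610.11047.
\bibitem{Zhang} A.~Zhang, Quantitative gap universality for Wigner matrices, arXiv:2507.20442.
\end{thebibliography}

\end{document}
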